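\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title{The geodesic connectedness problem and Lagrangian spectral invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The geodesic connectedness problem asks what remains of the Hopf--Rinow theorem for indefinite metrics. We answer it for compact domains with convex boundary, in every signature: any two interior points are joined by a geodesic, provided that no null geodesic is imprisoned. If no causal geodesic is imprisoned, every homotopy class of paths contains a geodesic. We assume no splitting, no symmetry and no restriction on conjugate points. The proof treats geodesics as chords between Lagrangians and confines these chords on the noncompact energy levels.
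\end{abstract}

\section{Introduction}

In 1931 Hopf and Rinow \cite{HR} showed that any two points of a complete Riemannian surface are joined by a geodesic. Minimizing length proves this in all dimensions and in every homotopy class. It also works in a compact domain with convex boundary, see \cite{BCGS}. For an indefinite metric there is nothing to minimize, and the conclusion fails for some Lorentzian tori and for de Sitter space. Avez \cite{Avez} and Seifert \cite{Seifert} recovered it for causally related points of a globally hyperbolic spacetime. To find a substitute for the Hopf--Rinow theorem that covers all pairs of points is the long-standing \emph{geodesic connectedness problem}, surveyed in \cite{Sanchez, CS}. Here we ask whether convexity of the boundary still forces connectedness.

The problem has a Hamiltonian formulation. Let $(N,g)$ be a semi-Riemannian manifold of dimension $n\geq2$ and of any signature. Equip $T^*N$ with its Liouville form $\lambda$ and the Hamiltonian
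$$
H(\xi):=\tfrac12\,g^{-1}(\xi,\xi).
$$
Geodesics from $q$ to $p$ are the chords of $H$ from $T_q^*N$ to $T_p^*N$. The action of a geodesic $\gamma$ parametrized on $[0,1]$ is
\begin{equation}\label{Energy}
E(\gamma):=\int_0^1\bigl(\lambda(X_H)-H\bigr)dt=\tfrac12\,g(\dot\gamma,\dot\gamma).
\end{equation}
If $g$ is indefinite, every level set of $H$ is noncompact in every fibre, and $E$ has infinite Morse index and coindex.

Earlier results get around this in one of two ways. The variational ones use extra structure: a Killing field, as in the theorem of Candela, Flores and S\'anchez on stationary spacetimes \cite{CFS}, or an orthogonal splitting, as in the work of Benci, Fortunato, Giannoni and Masiello \cite{BFM, GM, Masiello} and of Abbondandolo and Majer \cite{AM}. The convex regions treated in this way are adapted to that structure. The topological results control the exponential map instead. Beem and Parker \cite{BP} assume pseudoconvexity, that no geodesic is imprisoned, and that there are no conjugate points; see \cite{CF} for refinements. Alexander and Karr \cite{AK} assume that no null geodesic is imprisoned and that there is a proper convex function on the whole manifold, subject to conditions which rule out closed geodesics. To our knowledge, the case of a general convex domain was open even in Lorentzian signature.

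By a \emph{compact domain} we mean a compact connected set $M=\{r\leq0\}\subseteq N$, where $r$ is smooth and $dr\neq0$ along $\p M=\{r=0\}$. It is \emph{convex} if
\begin{equation}\label{Convex}
\Hess r(v,v)\geq0\qquad\text{for all } v\in T\p M .
\end{equation}
The causal character of $\p M$ is arbitrary and may vary from point to point. A nonconstant geodesic is \emph{imprisoned} in a compact set if its maximal forward extension stays in that set. It is \emph{null} if $g(\dot\gamma,\dot\gamma)=0$ and \emph{causal} if $g(\dot\gamma,\dot\gamma)\leq0$. We prove the following.

\begin{thm}\label{thm:main}
Let $M$ be a convex compact domain in a semi-Riemannian manifold of any signature. If no null geodesic is imprisoned in $M$, then any two interior points of $M$ are joined by a geodesic in the interior of $M$.
\end{thm}

For a Riemannian metric there are no null geodesics, and this is the classical statement. Spacelike and timelike geodesics may be imprisoned, so the exponential map need not be proper. If only spacelike geodesics can be imprisoned, we can also prescribe the homotopy class.

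\begin{thm}\label{thm:classes}
Let $M$ be a convex compact domain in which no causal geodesic is imprisoned. Then every path in $M$ between two interior points is homotopic, with fixed endpoints, to a geodesic in the interior of $M$. In particular, if $\pi_1(M)$ is infinite, the two points are joined by infinitely many geodesics.
\end{thm}

The condition on causal geodesics holds in every strongly causal spacetime \cite[Prop.~6.4.7]{HE}, hence in every globally hyperbolic one. For noncompact manifolds, convexity is needed only near infinity.

\begin{cor}\label{cor:open}
Let $(N,g)$ be connected. Suppose that there is a proper smooth function $r:N\to[0,\infty)$ with $\Hess r\geq0$ on $\ker dr$ outside a compact set. If no null geodesic is imprisoned in a compact set, then $N$ is geodesically connected. If no causal geodesic is imprisoned in a compact set, then every path is homotopic with fixed endpoints to a geodesic.
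\end{cor}

This contains the theorem of Alexander and Karr. Neither of the two hypotheses of Theorem \ref{thm:main} can be omitted, see Examples \ref{ex:torus} and \ref{ex:dS}.

Our strategy comes from the work of Cieliebak, Frauenfelder, Miranda and Wi\'sniewska \cite{CFMW} on the two-boost problem, continued in \cite{W1,W2}. They look for chords between cotangent fibres on the noncompact energy levels of a rotating system. They confine the chords by the sign of $\{H,\{H,r\}\}$ and bound them by their action using the Liouville field. They cut off the Hamiltonian without changing its chords, and they detect a chord by an invariant which survives deformations. We follow the same four steps; note that \eqref{Convex} says that $\{H,\{H,r\}\}\geq0$ wherever $r=\{H,r\}=0$.

In place of their Floer homology we use a single minimax value, and we replace the fibre $T^*_qN$ by the graph of $\Lambda\,df$ with $\Lambda$ large. The critical points of $f$ are concentrated near $q$, a device familiar from the proof that a closed exact Lagrangian meets every fibre, cf.\ \cite{LS}. The minimax chord has action $O(\Lambda)$, whereas a chord that does not start near $q$ has action of size $\Lambda^2$. The main new point is a cut-off which lets orbits cross $\p M$ in one direction only.

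\begin{rem}
If the interior of a compact domain is pseudoconvex in the sense of \cite{BP}, then \eqref{Convex} holds. Indeed, suppose that $\Hess r(v,v)<0$ for some $v\in T\p M$. Moving $v$ slightly inward gives geodesic segments in the interior whose endpoints stay in a compact subset and whose midpoints tend to $\p M$. So Theorem \ref{thm:main} applies to all pseudoconvex compact domains that imprison no null geodesic. We do not treat pseudoconvex open manifolds without a convex exhaustion.
\end{rem}

\begin{rem}
We do not know whether Theorem \ref{thm:classes} holds when both spacelike and timelike geodesics are imprisoned. Nor do we prove an analogue of Serre's multiplicity theorem for finite fundamental group.
\end{rem}

\section{Lagrangian spectral invariants}

This section constructs the minimax value. It is the variational solution of the Hamilton--Jacobi equation introduced by Chaperon and Sikorav, see \cite{Chaperon, Viterbo}, and \cite{Oh} for the Floer-theoretic version. The material is standard, and we include proofs in order to have the exact form that we need.

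\subsection{The action functional}

Let $X$ be a manifold without boundary, $\pi:T^*X\to X$ the projection, and $p\in X$. We call a Hamiltonian $G:T^*X\to\R$ \emph{tame} if
$$
G(\xi)=\xi(Y)+G_0(\xi)
$$
for a compactly supported vector field $Y$ on $X$ and some $G_0\in C_c^\infty(T^*X)$. For $f\in C^\infty(X)$, an \emph{$f$-chord} of $G$ is an orbit $z:[0,1]\to T^*X$ of $G$ from the graph of $df$ to $T_p^*X$. Its \emph{initial point} is $\pi z(0)$, and its \emph{action} is
$$
\A_f(z):=f(\pi z(0))+\int_0^1\bigl(\lambda(\dot z)-G(z)\bigr)dt .
$$

\begin{thm}\label{thm:spectral}
Let $G$ be tame and let $\F$ be the convex hull of finitely many functions in $C^\infty(X)$. There is a continuous function $u:\F\to\R$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $u(f)$ is the action of an $f$-chord.
\item $|u(f)-u(f')|\leq\sup_X|f-f'|$.
\item Suppose that $f+sk\in\F$ for all small $s\geq0$, and that $k\leq b$ at the initial point of every $f$-chord of action $u(f)$. Then
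$$
\limsup_{s\searrow0}\frac{u(f+sk)-u(f)}{s}\leq b .
$$
\end{enumerate}
\end{thm}

\subsection{Broken trajectories}

We first pass to Euclidean space, as in \cite{Brunella}, and then discretize.

\begin{lem}\label{lem:discrete}
There are a Euclidean space $W$, a nondegenerate quadratic form $Q$ on $W$, and smooth functions $S_f=Q+R+\bar f$ on $W$, for $f\in\F$, such that:
\begin{enumerate}
\item $R$ and $\bar f$ are bounded and have bounded gradients, and $R$ does not depend on $f$;
\item $\bar f$ is defined for every $f\in C^\infty(X)$, depends linearly on $f$, and satisfies $\sup|\bar f|\leq\sup|f|$;
\item each critical point $e$ of $S_f$ determines an $f$-chord $z$ with $S_f(e)=\A_f(z)$ and $\bar k(e)=k(\pi z(0))$ for all $k\in C^\infty(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K\subseteq X$ be a compact set containing $p$ such that $G$ vanishes over $X\setminus K$. Embed $X$ properly in $\R^d$ with $p=0$, and let $\pr$ be the retraction of a tubular neighbourhood. Choose $\chi:\R^d\to[0,1]$ with compact support in this neighbourhood and equal to $1$ near $K$. Set
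$$
\bar f(x):=\chi(x)f(\pr x),\qquad \bar G(x,y):=\chi(x)\,G\bigl(\pr x,\ y|_{T_{\pr x}X}\bigr).
$$
For $x\in X$ the vector $\p_y\bar G$ is tangent to $X$, and it vanishes if $x\notin K$. Hence the flow of $\bar G$ preserves $X\times\R^d$, and every orbit ending over $p$ starts over $K$. The restriction map $X\times\R^d\to T^*X$ is a submersion which pulls $\lambda$ back to $y\,dx$ and $G$ back to $\bar G$. It therefore sends $\bar f$-chords of $\bar G$ to $f$-chords of $G$ with the same initial point and action.

Tameness gives $|\p_x\bar G|\leq C(1+|y|)$. So $|y|$ is uniformly bounded up to time $1$ on the orbits that start on the graphs of $d\bar f$, $f\in\F$. Cutting off $\bar G$ at larger values of $|y|$ leaves these orbits unchanged. We may thus assume that $\bar G$ has compact support.

For large $m$ the time-$1/m$ map $(x,y)\mapsto(x',y')$ is $C^1$-close to the identity, so $(x',y)$ are global coordinates on its graph. Define $h$ by
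$$
\langle y,x'-x\rangle-h(x',y)=\int_0^{1/m}(y\,dx-\bar G\,dt),
$$
where the integral is taken along the orbit. The differential of the right-hand side is $y'dx'-y\,dx$. Hence $h$, which has compact support, satisfies $x'-x=\p_yh$ and $y-y'=\p_{x'}h$. On $W:=(\R^{2d})^m$ set, with $x_m:=0$,
$$
S_f(x_0,y_0,\dots,x_{m-1},y_{m-1}):=\bar f(x_0)+\sum_{j=0}^{m-1}\Bigl(\langle y_j,x_{j+1}-x_j\rangle-h(x_{j+1},y_j)\Bigr).
$$
The form $Q:=\sum\langle y_j,x_{j+1}-x_j\rangle$ is nondegenerate. The critical point equations say that $y_0=d\bar f(x_0)$ and that the $(x_j,y_j)$ are consecutive points of an orbit ending over $0$. The critical value is the action of this orbit.
\end{proof}

\subsection{Defining the spectral invariant}

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
Split $W=W^-\oplus W^+$ into the negative and positive eigenspaces of $Q$. Let $\Gamma$ be the set of continuous maps $\sigma:W^-\to W$ which agree with the inclusion outside a compact set, and define
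$$
u(f):=\inf_{\sigma\in\Gamma}\ \sup_{W^-}\,S_f\circ\sigma .
$$
By degree theory every $\sigma\in\Gamma$ meets $W^+$, so $u(f)$ is finite. Since $|\nabla S_f|\to\infty$ at infinity, the Palais--Smale condition holds, and $u(f)$ is a critical value by the minimax principle. This proves (a). The inequality $|u(f)-u(f')|\leq\sup|\bar f-\bar f'|$ gives continuity and (b).

For (c), write $S:=S_f$ and $c:=u(f)$, and fix $b<b''<b'$. At critical points on the level $c$ we have $\bar k\leq b$. So there is $\delta>0$ such that $|\nabla S|\geq\delta$ on $\{|S-c|\leq2\delta,\ \bar k\geq b''\}$. Choose $\beta:W\to[0,1]$ supported in this set and equal to $1$ on $\{|S-c|\leq\delta,\ \bar k\geq b'\}$. The vector field
$$
V:=-\bigl(\sup|\bar k|+|b'|\bigr)\,\beta\,\frac{\nabla S}{|\nabla S|^2}
$$
is bounded. It satisfies $dS(V)\leq0$ everywhere and $dS(V)+\bar k\leq b'$ on $\{|S-c|\leq\delta\}$, and its flow $\Phi_s$ preserves $\Gamma$.

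For small $s>0$ choose $\sigma\in\Gamma$ with $S\circ\sigma\leq c+s^2$, and let $e$ lie in the image of $\sigma$. If $S(\Phi_se)<c-\delta$, then $(S+s\bar k)(\Phi_se)\leq c+b's$ because $s$ is small. Otherwise $\Phi_te$ stays in $\{|S-c|\leq\delta\}$ for $t\in[0,s]$, and there
$$
\frac{d}{dt}(S+t\bar k)(\Phi_te)=dS(V)+\bar k+t\,d\bar k(V)\leq b'+Ct .
$$
In both cases we get $u(f+sk)\leq c+b's+O(s^2)$. Now let $b'\searrow b$.
\end{proof}

\section{Bounds on the geodesics}

We now bring the geodesic flow of a convex domain into the setting of Theorem \ref{thm:spectral} and deduce Theorem \ref{thm:main}. In this section $M$ is a convex compact domain that imprisons no null geodesic.

We shrink $N$ to a collar neighbourhood of $M$, so that it deformation retracts onto $M$. We fix a complete Riemannian metric on $N$, with norm $|\cdot|$. Gradients and Hessians refer to $g$. For a Hamiltonian $G$, the derivative of $r$ along its flow is
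$$
\{G,r\}(\xi)=\frac{d}{ds}\Big|_{s=0}G(\xi+s\,dr).
$$
For $\delta>0$ consider the compact, fibrewise convex set
$$
\G_\delta:=\bigl\{\xi\in T^*N|_M\ \big|\ |\xi|\leq1/\delta,\ \text{ and }\ \{H,r\}(\xi)\geq\delta\ \text{ if }\ r>-\delta\bigr\}.
$$
With a view to Theorem \ref{thm:classes} we work on a connected covering $\wt N\to N$. We write $\wt M$ for the preimage of $M$ and lift all data.

\begin{define}
A function $f\in C^\infty(\wt N)$ is \emph{outward} if the graph of $df$ over $\wt M$ projects into $\G_\delta$ for some $\delta>0$.
\end{define}

For $\wt N=N$ this just means that $g(\nabla f,\nabla r)>0$ along $\p M$.

\begin{prop}\label{prop:cutoff}
Let $p$ be an interior point of $\wt M$ and let $\F$ be the convex hull of finitely many outward functions. There is a tame Hamiltonian $G$ on $T^*\wt N$ with the following property. For $f\in\F$, every $f$-chord of $G$ is the lift to $T^*\wt N$ of a geodesic $\gamma:[0,1]\to\wt M$ with
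\begin{equation}\label{Chord}
\dot\gamma(0)=\nabla f(\gamma(0)),\qquad\gamma(1)=p,
\end{equation}
and its action is $f(\gamma(0))+E(\gamma)$.
\end{prop}

The proof occupies the next three subsections.

\subsection{The bounds on the velocity}

\begin{lem}\label{lem:speed}
There is a constant $C$ such that:
\begin{enumerate}
\item every geodesic $\gamma:[0,t]\to M$ satisfies $|\dot\gamma(t)|\leq C|\dot\gamma(0)|$;
\item every geodesic $\gamma:[0,1]\to M$ satisfies $\max|\dot\gamma|^2\leq C(1+|E(\gamma)|)$.
\end{enumerate}
\end{lem}

\begin{proof}
The null vectors over $M$ with $|v|=1$ form a compact set, and the geodesic of each of them reaches $\{r>0\}$. By continuous dependence there are $\eps,T>0$ with the following property. If $v$ lies over $M$, $|v|=1$ and $|g(v,v)|\leq\eps$, then the geodesic of $v$ leaves $M$ before time $T$, and until then its speed lies in $[1/T,T]$.

Let $\gamma$ be nonconstant and put $v:=\dot\gamma(t)/|\dot\gamma(t)|$. If $|g(v,v)|>\eps$, then $|\dot\gamma(t)|^2\leq|g(\dot\gamma,\dot\gamma)|/\eps$. This gives both estimates, because $g(\dot\gamma,\dot\gamma)$ is constant.

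Suppose that $|g(v,v)|\leq\eps$. The geodesic of $-v$ reaches $\gamma(0)$ without leaving $M$, so $|\dot\gamma(0)|/|\dot\gamma(t)|\geq1/T$. This gives (1). In the situation of (2), the geodesic of $v$ or of $-v$ stays in $M$ for time $|\dot\gamma(t)|/2$, so $|\dot\gamma(t)|\leq2T$.
\end{proof}

\subsection{The maximum principle}

The next lemma is known for convex hypersurfaces in Riemannian and Finsler manifolds \cite{BCGS}. The signature plays no role in it.

\begin{lem}\label{lem:tangent}
A geodesic segment in $M$ which is tangent to $\p M$ at some time is contained in $\p M$.
\end{lem}

\begin{proof}
Put $a:=-r\circ\gamma\geq0$ and suppose that $a(0)=\dot a(0)=0$. The submanifold $T\p M\subseteq TN$ is cut out transversely by $r$ and $dr(v)$. Hence $\dot\gamma$ lies within distance $O(a+|\dot a|)$ of $T\p M$, and \eqref{Convex} gives, for small $t$,
$$
\ddot a=-\Hess r(\dot\gamma,\dot\gamma)\leq C(a+|\dot a|).
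$$
Fix a small $t>0$ and let $\mu:=\max_{[0,t]}\dot a\geq0$. Then $a\leq t\mu$ on $[0,t]$. Suppose that $\mu>0$, and integrate the inequality up to a time where $\dot a=\mu$, starting from the last preceding zero of $\dot a$. This gives $\mu\leq Ct(1+t)\mu$, which is false for small $t$. So $\mu=0$, and $a$ vanishes on $[0,t]$. The same holds backward in time. Thus the set of times of tangency is open and closed.
\end{proof}

\subsection{Cutting off the Hamiltonian}

\begin{lem}\label{lem:oneway}
For every $\delta>0$ there is a tame Hamiltonian $\widehat H$ on $T^*N$ with the following property. Every orbit $z:[0,1]\to T^*N$ of $\widehat H$ which ends over the interior of $M$ lies entirely over the interior of $M$. If in addition $z(0)\in\G_\delta$, then $z$ is an orbit of $H$, and $\widehat H=H$ along it.
\end{lem}

\begin{proof}
Let $\K$ be the union of all orbit segments of $H$ of duration at most $1$ which start in $\G_\delta$ and lie over $M$. By Lemma \ref{lem:speed}(1) it is compact, say $\K\subseteq\{|\xi|<R\}$. Write $\Sigma:=T^*N|_{\p M}$ and $w:=\{H,r\}$. We claim that
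\begin{equation}\label{wPositive}
w>0\qquad\text{on }\K\cap\Sigma .
\end{equation}
At the start of a segment this holds by the definition of $\G_\delta$. At a later time $w\geq0$, because the segment arrives from $M$. If $w=0$ there, then by Lemma \ref{lem:tangent} the segment lies over $\p M$ and starts with $w=0$, which is impossible.

We construct a tame $\widehat H$ such that
\begin{equation}\label{OneWay}
\widehat H=H\ \text{ near }\K,\qquad\{\widehat H,r\}>0\ \text{ on all of }\Sigma .
\end{equation}
Let $Y$ be a compactly supported vector field which equals the Riemannian gradient of $r$ near $\p M$, and put $\rho(\xi):=\xi(Y)$. Near $\p M$ write $\xi=\xi^\top+\rho\,dr/|dr|^2$. In these variables $\{\,\cdot\,,r\}=|dr|^2\,\p_\rho$, and $w$ is an affine function of $\rho$.

Let $\zeta\in\Sigma$ satisfy $w(\zeta)\leq0$. One of the two closed half-lines from $\zeta$ in the $\rho$-direction lies in $\{w\leq0\}$, so it misses $\K$ by \eqref{wPositive}. Set
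$$
\Theta_\zeta(\xi):=\beta(\xi^\top)\,\theta(\rho).
$$
Here $\beta\geq0$ is a bump function on the total space of the covectors $\xi^\top$ with $\beta(\zeta^\top)>0$. The function $\theta$ is nondecreasing, satisfies $\theta'(\rho(\zeta))>0$, and is supported in a slightly longer half-line. As $\K$ is compact, we can choose the supports so that $\Theta_\zeta$ vanishes near $\K$. By construction $\{\Theta_\zeta,r\}\geq0$, with strict inequality at $\zeta$.

Finitely many of the sets $\{\{\Theta_\zeta,r\}>0\}$ cover the compact set $\Sigma\cap\{w\leq0,\ |\xi|\leq R+1\}$. Let $\Theta$ be the sum of the corresponding functions. For large $C_1$, the function $H_1:=H+C_1\Theta$ equals $H$ near $\K$ and satisfies $\{H_1,r\}>0$ on $\Sigma\cap\{|\xi|\leq R+1\}$.

Next choose $\chi\in C_c^\infty(T^*N)$ equal to $1$ near $T^*N|_M\cap\{|\xi|\leq R+1\}$. Choose a nondecreasing function $\vartheta$ with $\vartheta=0$ on $[0,R^2]$ and $\vartheta=1$ on $[(R+1)^2,\infty)$. Define
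$$
\widehat H:=\chi H_1+C_2\,\rho\,\vartheta(|\xi|^2).
$$
This Hamiltonian is tame and equals $H$ near $\K$. On $\Sigma$ we have
$$
\{\rho\,\vartheta(|\xi|^2),r\}=|dr|^2\,\vartheta+2\rho^2\vartheta'\geq0,
$$
and the right-hand side equals $|dr|^2$ for $|\xi|\geq R+1$. Since $\{\chi H_1,r\}$ is bounded, \eqref{OneWay} holds for large $C_2$.

By \eqref{OneWay} the set $\{r\geq0\}$ is forward invariant under the flow of $\widehat H$. This proves the first assertion. Now let $z(0)\in\G_\delta$. If $z|_{[0,t]}$ is an orbit of $H$, then it lies in $\K$, near which the two Hamiltonians agree. So the set of such $t$ is open and closed in $[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cutoff}]
The graphs over $\wt M$ of all $df$, $f\in\F$, project into a common $\G_\delta$. Lift the Hamiltonian $\widehat H$ of Lemma \ref{lem:oneway} to $T^*\wt N$. By tameness the base velocity of its orbits is bounded by some constant $L$. Choose $\beta\in C_c^\infty(\wt N,[0,1])$ equal to $1$ on the ball of radius $L+1$ around $p$, and put $G:=\beta\widehat H$.

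Then $G$ is tame and its base velocity is again at most $L$. So every $f$-chord of $G$ stays over the ball of radius $L$, and it is an orbit of $\widehat H$. By Lemma \ref{lem:oneway} it starts over $\wt M$, hence above $\G_\delta$, and it is an orbit of $H$ lying over $\wt M$. The formula for the action follows from \eqref{Energy}.
\end{proof}

\subsection{Outward functions}

At the points where $\nabla r$ is null, it is tangent to $\p M$. So the existence of an outward function needs an argument, and this argument uses both of our hypotheses. It follows the usual construction of an escape function, cf.\ \cite{DH}.

\begin{lem}\label{lem:outward}
There is an outward function $f\in C_c^\infty(N)$.
\end{lem}

\begin{proof}
Put $\sigma:=g(\nabla r,\nabla r)$ and $Z:=\p M\cap\{\sigma=0\}$. Let $\varphi_t$ be the flow of a compactly supported vector field which equals $\nabla r$ near $M$.

We claim that no forward orbit $c$ of this flow stays in $Z$. Along such an orbit we would have $\nabla r\in T\p M$ and
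$$
2\Hess r(\nabla r,\nabla r)=d\sigma(\nabla r)=0 .
$$
As $\Hess r$ is semidefinite on $T\p M$, this implies $\Hess r(\nabla r,v)=0$ for all $v\in T\p M$. In other words, $\nabla_{\dot c}\dot c\in(T\p M)^\perp=\R\,\dot c$. So $c$ is a reparametrized null geodesic. It has infinite Riemannian length, hence it is inextendible and imprisoned in $M$. This contradiction proves the claim.

For $x\in Z$ choose $\tau>0$ with $\varphi_\tau(x)\notin Z$. Choose a bump function $\beta\geq0$ with $\beta(x)>0$ and $\varphi_\tau(\operatorname{supp}\beta)\cap Z=\emptyset$. The derivative of $\int_0^\tau\beta\circ\varphi_{-t}\,dt$ along the flow is $\beta-\beta\circ\varphi_{-\tau}$, which equals $\beta$ on $Z$. A finite sum $f_1$ of such functions therefore satisfies $df_1(\nabla r)>0$ on $Z$. Along $\p M$ we have
$$
d(f_1+C\sigma r)(\nabla r)=df_1(\nabla r)+C\sigma^2,
$$
and this is positive for large $C$. Finally, cut off $f_1+C\sigma r$ away from $M$.
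\end{proof}

Fix an interior point $q$ of $\wt M$ and a chart centred at $q$. Write $B_s$ for the open coordinate ball of radius $s$. We scale the chart so that $\overline B_2$ lies in the interior of $\wt M$.

\begin{lem}\label{lem:shrink}
For $0<\eps<1$ there are diffeomorphisms $\psi_\eps$ of $\wt N$, supported in $B_2$, with the following property. Let $P\supseteq B_2$ be compact, and let $f$ be a function whose critical points in $P$ all lie in $B_1$. Then there is $c>0$, independent of $\eps$, such that
$$
|\nabla(f\circ\psi_\eps)|\geq c\qquad\text{on }P\setminus B_\eps .
$$
\end{lem}

\begin{proof}
Let $\psi_\eps(x):=\varrho(|x|)\,x/|x|$. Here $\varrho$ is linear near $0$, equals the identity near $2$, and satisfies $\varrho(\eps)=1$, $\varrho(s)\geq s$ and $\varrho'\geq1/4$. In the chart, the singular values of $d\psi_\eps$ are $\varrho'$ and $\varrho(s)/s$, so they are at least $1/4$. Moreover $\psi_\eps$ maps $P\setminus B_\eps$ onto the compact set $P\setminus B_1$, on which $df\neq0$.
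\end{proof}

\subsection{Connecting two points}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\wt N=N$, and let $p,q$ be interior points of $M$. Perturb the function of Lemma \ref{lem:outward} so that it is Morse on $M$. It then has finitely many critical points in $M$, all in the interior. The interior is connected and $n\geq2$, so a diffeomorphism with compact support in the interior moves all of them into $B_1$.

Call the resulting outward function $f$ and put $f_\eps:=f\circ\psi_\eps$. Let $c$ be the constant of Lemma \ref{lem:shrink} for $P=M$, and set
$$
A:=\sup_N|f|+\tfrac12\max_M|g(\nabla f,\nabla f)| .
$$
For $\Lambda\geq1$ and $0<\eps<1$ let $\F$ be the segment from $f$ to $\Lambda f_\eps$. Apply Theorem \ref{thm:spectral} to the Hamiltonian of Proposition \ref{prop:cutoff}. The function $u$ depends on $\Lambda$ and $\eps$, but (a) and (b) give the uniform bounds
$$
|u(f)|\leq A,\qquad|u(\Lambda f_\eps)|\leq(\Lambda+2)A .
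$$
So there is a geodesic $\gamma_\eps:[0,1]\to M$ ending at $p$ with
$$
\dot\gamma_\eps(0)=\Lambda\nabla f_\eps(\gamma_\eps(0)),\qquad\bigl|\Lambda f_\eps(\gamma_\eps(0))+E(\gamma_\eps)\bigr|\leq(\Lambda+2)A .
$$
It follows that $|E(\gamma_\eps)|\leq4A\Lambda$. By Lemma \ref{lem:speed}(2),
\begin{equation}\label{SqrtBound}
\max|\dot\gamma_\eps|\leq\sqrt{C(1+4A\Lambda)} .
\end{equation}
Now fix $\Lambda$ so large that the right-hand side is less than $c\Lambda$. This choice does not depend on $\eps$. Then $|\nabla f_\eps(\gamma_\eps(0))|<c$, and so $\gamma_\eps(0)\in B_\eps$.

Let $\eps\to0$. By \eqref{SqrtBound} a subsequence of the $\gamma_\eps$ converges to a geodesic in $M$ from $q$ to $p$. By Lemma \ref{lem:tangent} it does not touch $\p M$.
\end{proof}

\section{Geodesics in a given homotopy class}

This section proves Theorem \ref{thm:classes}. We assume that no causal geodesic is imprisoned in $M$, and we let $\wt N$ be the universal cover. We have to join two given interior points $p,q$ of $\wt M$ by a geodesic.

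An outward function on $\wt M$ may have infinitely many critical points, and we cannot move all of them into $B_1$. We will move finitely many of them and raise the others above the minimax level. This works because the action is now bounded from below.

\subsection{The lower bound on the action}

\begin{lem}\label{lem:lower}
There is $C_0>0$ such that every geodesic $\gamma:[0,1]\to\wt M$ satisfies $E(\gamma)\geq-C_0$. If $E(\gamma)\leq a$ for some $a\geq0$, then
$$
\max|\dot\gamma|\leq\ell(a):=\sqrt{C(1+C_0+a)} .
$$
\end{lem}

\begin{proof}
The vectors over $M$ with $|v|=1$ and $g(v,v)\leq0$ form a compact set. So their geodesics leave $M$ before a common time $T$. If $E(\gamma)\leq0$, then $|\dot\gamma(0)|\leq T$, and this bounds $|E(\gamma)|$. The second assertion follows from Lemma \ref{lem:speed}(2).
\end{proof}

Fix a compact connected set $D\subseteq\wt M$ which contains $\overline B_2$ and all points that can be joined to $p$ by a path in $\wt M$ of Riemannian length at most $\ell(3)$.

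\begin{lem}\label{lem:wall}
There are outward functions $F_0$ and $F=F_0+k$ on $\wt N$ such that:
\begin{enumerate}
\item $F_0\geq0$, $k\geq0$ and $|g(\nabla F_0,\nabla F_0)|\leq1$ on $\wt M$;
\item $F_0\leq1$ and $k=0$ on $D$;
\item the set $P:=\wt M\cap\{F\leq C_0+3\}$ is compact, and all critical points of $F$ in $P$ lie in $B_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Smoothing the Riemannian distance from $p$ gives a proper nonnegative function on $\wt N$ with bounded differential. Add a small multiple of it to the lift of the function in Lemma \ref{lem:outward}. After adding a constant and perturbing, we obtain a proper outward Morse function $F_1\geq0$.

Choose $b>\max_DF_1$, and let $U$ be the component of $\wt M\cap\{F_1<b\}$ containing $D$. It is precompact, and it contains finitely many critical points, none of them on $\p\wt M$. We compose $F_1$ with a diffeomorphism that has compact support in $U\setminus\p\wt M$, and so arrange that they all lie in $B_1$. This does not change $U$.

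Put $F_0:=\tau F_1$, with $\tau>0$ so small that the conditions on $F_0$ in (1) and (2) hold. Choose a nondecreasing function $\kappa$ which vanishes up to $\max_DF_1$ and equals $C_0+4$ on a neighbourhood of $[b,\infty)$. Define
$$
k:=\kappa\circ F_1\ \text{ on }U,\qquad k:=C_0+4\ \text{ on }\wt M\setminus U .
$$
This function is smooth on $\wt M$, and we extend it smoothly to $\wt N$. We have $dF=(\tau+\kappa'\circ F_1)\,dF_1$ on $U$ and $dF=\tau\,dF_1$ on $\wt M\setminus U$. So $F$ is outward and has the same critical points in $\wt M$ as $F_1$. Finally $P\subseteq U$, which gives (3).
\end{proof}

\subsection{The growth of the spectral invariant}

Put $F_\eps:=F\circ\psi_\eps$. For $\Lambda\geq1$ let $\F$ be the convex hull of $F_0$, $F$, $F_\eps$ and $\Lambda F_\eps$. Let $u$ be given by Proposition \ref{prop:cutoff} and Theorem \ref{thm:spectral}. The following monotonicity argument is in the spirit of Struwe \cite{Struwe}.

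\begin{lem}\label{lem:growth}
We have $u(\Lambda F_\eps)+C_0\leq\Lambda(C_0+3)$.
\end{lem}

\begin{proof}
An $F_0$-chord has $|E|\leq1/2$, so it starts in $D$ by Lemma \ref{lem:lower}. Hence $u(F_0)\leq2$.

Consider the functions $F_0+sk$, $s\in[0,1]$, which are nonnegative on $\wt M$. A chord of action at most $3$ has $E\leq3$, so it starts in $D$, where $k=0$. By Theorem \ref{thm:spectral}(c), the upper right derivative of $s\mapsto u(F_0+sk)$ is nonpositive wherever this function is at most $3$. By continuity, $u(F)\leq2$. Since $0\leq F\leq1$ on $B_2$, we have $|F_\eps-F|\leq1$. So $u(F_\eps)\leq3$ by (b).

Now let $1\leq s<\Lambda$. By Lemma \ref{lem:lower}, an $sF_\eps$-chord $\gamma$ of action $u(sF_\eps)$ satisfies
$$
F_\eps(\gamma(0))=\frac{u(sF_\eps)-E(\gamma)}{s}\leq\frac{u(sF_\eps)+C_0}{s}.
$$
By (c), the right-hand side bounds the upper right derivative of $s\mapsto u(sF_\eps)$. Therefore $(u(sF_\eps)+C_0)/s$ is nonincreasing. At $s=1$ it is at most $C_0+3$.
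\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
By Lemma \ref{lem:growth} there is a geodesic $\gamma_\eps$ in $\wt M$ which satisfies \eqref{Chord} for $f=\Lambda F_\eps$ and
$$
\Lambda F_\eps(\gamma_\eps(0))+\bigl(E(\gamma_\eps)+C_0\bigr)\leq\Lambda(C_0+3).
$$
Both terms on the left are nonnegative. Hence $F_\eps(\gamma_\eps(0))\leq C_0+3$. Since $\psi_\eps$ is supported in $B_2\subseteq P$, this means that $\gamma_\eps(0)\in P$. Moreover, by Lemma \ref{lem:lower},
$$
\max|\dot\gamma_\eps|\leq\ell\bigl(\Lambda(C_0+3)\bigr).
$$
Let $c$ be the constant of Lemma \ref{lem:shrink} for $F$ and $P$. Fix $\Lambda$ with $\ell(\Lambda(C_0+3))<c\Lambda$. Then $\gamma_\eps(0)\in B_\eps$ for every $\eps$. As $\eps\to0$, a subsequence converges to a geodesic in $\wt M$ from $q$ to $p$. It avoids the boundary by Lemma \ref{lem:tangent}.

The lifts $p$ and $q$ were arbitrary, so every homotopy class contains a geodesic.
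\end{proof}

\section{Non-compact manifolds and examples}

It remains to prove Corollary \ref{cor:open} and to show that our hypotheses are needed.

\begin{proof}[Proof of Corollary \ref{cor:open}]
Take any path between the two given points. Let $a$ be a regular value of $r$ so large that $\{r<a\}$ contains both the path and the exceptional compact set. The component of $\{r\leq a\}$ containing the path is a convex compact domain in a neighbourhood of itself, with defining function $r-a$. Now apply Theorems \ref{thm:main} and \ref{thm:classes}.
\end{proof}

\begin{ex}
Suppose that outside a compact set $N$ is the complement of a ball in $\R^n$. Suppose also that $g_{ij}$ tends to a constant nondegenerate form and that $\p_kg_{ij}=o(1/|x|)$. The Hessian of $|x|^2/2$ is $\delta_{ij}-\sum_k\Gamma^k_{ij}x^k$, which is positive definite for large $|x|$. So Corollary \ref{cor:open} applies, whatever the topology and the metric in the compact part, as soon as no null geodesic is imprisoned. In particular, every strongly causal spacetime of this form is geodesically connected.
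\end{ex}

The last two examples are classical, see \cite{Sanchez}.

\begin{ex}\label{ex:torus}
The hypothesis on null geodesics cannot be dropped. Let $M=N=(\R/4\pi\Z)\times(\R/\Z)$, which is convex because $\p M=\emptyset$, with
$$
g=\cos x\,(dx^2-dy^2)+2\sin x\,dx\,dy .
$$
The momentum $\eta$ dual to $y$ is conserved, and $\dot x=\xi\cos x+\eta\sin x$. Consider a geodesic from $\{x=0\}$ to $\{x=2\pi\}$. It must reach $\pi/2$ and $3\pi/2$ with $\dot x\geq0$, or $-\pi/2$ and $-3\pi/2$ with $\dot x\leq0$. In both cases $\eta=0$. But then $\dot x=\xi\cos x$, and $x$ never reaches a zero of the cosine. So no such geodesic exists.
\end{ex}

\begin{ex}\label{ex:dS}
Convexity cannot be dropped either. Consider de Sitter space $\{\langle x,x\rangle=1\}$ in Minkowski space $\R^{n,1}$. Up to scaling of the parameter, the geodesics from $p$ are
$$
p\cos t+v\sin t,\qquad p+tv,\qquad p\cosh t+v\sinh t,
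$$
with $v\perp p$. They all satisfy $\langle p,\gamma(t)\rangle\geq-1$, and the causal ones are unbounded. So a slab $\{|x^0|\leq T\}$ is a compact domain that imprisons no causal geodesic. For large $T$ its interior contains points $p,q$ with $\langle p,q\rangle<-1$, and no geodesic joins them.
\end{ex}

\end{document}
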